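\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\epsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\OS}{\operatorname{OS}}
\newcommand{\pol}{\mathrm{pol}}

\begin{document}

\title[Frobenius manifolds and quantum $W$-algebras]{Frobenius manifolds from quantum $W$-algebras of Coxeter type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $W$-algebras for the non-crystallographic Coxeter groups $H_3$ and $H_4$. Thus every irreducible semisimple polynomial Frobenius manifold with positive degrees and dimension at least three is the dispersionless limit of a vertex algebra. In types $A$, $D$, $E$ and $H$ we prove that this vertex algebra is determined by its central charge.
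\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dinar \cite{Din} attaches a polynomial Frobenius manifold to each simple Lie algebra by taking the dispersionless limit of its principal classical $W$-algebra. The aim of this work is to free this correspondence from the Lie algebra and to invert it.

The tangent spaces of a Frobenius manifold are Frobenius algebras whose structure constants are the third derivatives of a potential. The manifold is polynomial if the potential is, and semisimple if the generic tangent algebra is. By the theorems of Dubrovin \cite{Dub} and Hertling \cite[Theorem 5.25]{Her}, the irreducible semisimple polynomial Frobenius manifolds with positive degrees are the orbit spaces of the finite irreducible Coxeter groups. Lie algebras account only for the Weyl groups \cite{DLZ}. Two questions remain. Do the non-crystallographic groups also come from $W$-algebras? Does the Frobenius manifold determine the $W$-algebra?

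Let $G$ be a finite irreducible Coxeter group with degrees $2=d_1<d_2\le\dots\le d_r$. By a \textbf{$W$-algebra of type $G$} we mean a vertex algebra, freely generated by fields of weights $d_1,\dots,d_r$, whose operator products reduce in the dispersionless limit to the Poisson bracket of the orbit space of $G$ (Definition \ref{def}). The principal $W$-algebra $\W^k(\g)$ at a noncritical level is an example, with $G$ the Weyl group of $\g$. We write $H_2=I_2(5)$. Our main results are the following.

\begin{thm}\label{main}
There exist $W$-algebras of types $H_2$, $H_3$ and $H_4$ with the following central charges, for either choice of sign.
\[
\begin{array}{c|c|c}
G&\text{weights of the generators}&c\\ \hline
H_2&2,\ 5&134\pm60\sqrt5\\
H_3&2,\ 6,\ 10&735\pm330\sqrt5\\
H_4&2,\ 12,\ 20,\ 30&8308\pm3720\sqrt5
\end{array}
\]
Consequently, every irreducible semisimple polynomial Frobenius manifold with positive degrees and dimension at least three is the dispersionless limit of a $W$-algebra.
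\end{thm}

\begin{thm}\label{unique}
Let $G$ be of type $A$, $D$, $E$ or $H$. Two $W$-algebras of type $G$ with the same central charge are isomorphic. In particular, for a simply laced simple Lie algebra $\g$ with Weyl group $G$, the $W$-algebras of type $G$ are exactly the algebras $\W^k(\g)$ with $k$ noncritical.
\end{thm}

Theorem \ref{unique} holds at every value of $c$. The vertex algebra is not assumed to be simple, to belong to a family, or to have a free field realization.

Let us recall why one would not expect Theorem \ref{main}. Bowcock and Watts \cite{BW} (see also \cite{FOT}) showed that the weights of a positive definite classical $W$-algebra are those of an $sl_2$-embedding in a reductive Lie algebra. For $H_3$ and $H_4$ this Lie algebra would have to be simple of dimension $33$ and $124$, and no such algebras exist. Our examples escape this obstruction because they are quantum. At one value of the background charge, a normal ordering term cancels the classical obstruction.

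The idea behind both theorems is to work along the mirrors of $G$. Near a mirror the algebra looks like a Virasoro algebra tensored with free bosons, and Hartogs-type arguments control the deeper strata. For existence, we intersect one such subalgebra of the Heisenberg algebra for each simple root. We prove that the intersection has the expected size as soon as this holds in rank two, and we settle the pentagon by a short calculation. For uniqueness, we bound the second Poisson cohomology of the orbit space. It has at most one relevant class for each conjugacy class of reflections.

We end by relating these results to earlier work. Describing $\W^k(\g)$ by intersecting Virasoro subalgebras, or kernels of screening operators, goes back to Fateev--Lukyanov \cite{FL} and Feigin--Frenkel \cite{FF}; see also \cite{BFN}. Solutions of the associativity constraints with weights $2,5$ at $c=134\pm60\sqrt5$ are known from direct calculations \cite{Bl,KW,BS}, and we do not claim these two values as new. To our knowledge the algebras of types $H_3$ and $H_4$ are new. Dinar's later construction \cite{Din2} produces further Frobenius manifolds, again from Weyl groups. Linshaw \cite{Lin} characterized the $W$-algebras of type $A$, under different hypotheses, through a universal two-parameter algebra. Deformations of freely generated vertex algebras and of chiral quantizations are studied in \cite{KQ,BN}. Our cohomological argument starts from Getzler's calculation for a constant bracket \cite{Get}. The classes it finds on the mirrors are analogues of the central invariants used in \cite{DLZ}.

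\section{Preliminaries}

\subsection{Frobenius manifolds and $W$-algebras}

Let $G$ be a finite irreducible reflection group of a Euclidean space of dimension $r$, and let $\h$ be the complexification of this space. We identify $\h$ with $\h^*$ and fix orthonormal coordinates $x_1,\dots,x_r$. Let $s_1,\dots,s_r$ be the simple reflections and $\alpha_1,\dots,\alpha_r$ the simple roots, normalized to length one. We fix homogeneous generators $u_1=\frac12\sum x_a^2,\ u_2,\dots,u_r$ of $R=\C[\h]^G$, with $\deg u_i=d_i$.

Let $B=\C[x_a^{(n)}:n\ge0]$ be the algebra of differential polynomials, with derivation $\partial$, also written as a prime. It is a Poisson vertex algebra with $\{x_a{}_\lambda x_b\}=\delta_{ab}\lambda$; see \cite{BDK} for this language. We use two gradings. The \textbf{weight} of $x_a^{(n)}$ is $n+1$ and its \textbf{order} is $n$. The variable $\lambda$ has weight and order $1$.

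For a reflection subgroup $G'\subset G$, let $B_{G'}$ be the differential subalgebra generated by $\C[\h]^{G'}$. It is freely generated by the basic invariants of $G'$, since their Jacobian is nonzero. Thus each of its components of fixed order is a free $\C[\h]^{G'}$-module of finite rank. For a reflection $s$ we write $B_s=B_{\langle s\rangle}$, and we put $B_i=B_{s_i}$. Note that $B_s$ is strictly smaller than the algebra $B^s$ of all $s$-invariants.

Invariant one-forms are $R$-linear combinations of the $du_l$ \cite{Sol}. Hence $B_G$ is closed under the bracket:
\begin{equation}\label{hydro}
\{u_i{}_\lambda u_j\}=\sum_a\frac{\partial u_j}{\partial x_a}(\lambda+\partial)\frac{\partial u_i}{\partial x_a}
=g^{ij}(u)\lambda+\sum_l\Gamma^{ij}_l(u)\,u_l' .
\end{equation}
This is the Poisson bracket of hydrodynamic type of the metric $g^{ij}=(du_i,du_j)$. By \cite{Sai,Dub}, the metrics $g^{ij}$ and $\partial g^{ij}/\partial u_r$ form the flat pencil that defines the polynomial Frobenius structure of degree $1-2/d_r$ on $\h/G$. So \eqref{hydro} determines the Frobenius manifold.

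A vertex algebra is \textbf{freely generated} by $W_1,\dots,W_r$ if the normally ordered monomials in the $W_i^{(n)}$, with the factors arranged in a fixed way, form a basis. For $f\in B_G[\lambda]$ we denote by $f(W)$ the result of replacing each monomial in the $u_i^{(n)}$ by the corresponding basis element.

\begin{defn}\label{def}
A \textbf{$W$-algebra of type $G$} is a graded vertex algebra, freely generated by fields $W_i$ of weights $d_i$, such that
\begin{equation}\label{ope}
[W_i{}_\lambda W_j]=\sum_{k\ge1}P_k^{ij}(W),
\end{equation}
where $P_k^{ij}\in B_G[\lambda]$ has order $k$ and $P_1^{ij}$ is the bracket \eqref{hydro}. We call the Frobenius manifold $\h/G$ its \textbf{dispersionless limit}.
\end{defn}

The sum \eqref{ope} is finite, since each $P_k^{ij}$ has weight $d_i+d_j-1$. For the same reason $[W_1{}_\lambda W_1]=(\partial+2\lambda)W_1+c\lambda^3/12$ for a number $c$, the \textbf{central charge}.

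\begin{lem}\label{hartogs}
\begin{enumerate}
\item Let $s$ be a reflection with root $\alpha$. An $s$-invariant element of $B$ of order $k$ that is divisible by $\alpha^{2k}$ lies in $B_s$.
\item If $G'$ is generated by the $s_i$ with $i\in I$, then $B_{G'}=\bigcap_{i\in I}B_i$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $B_s$ is generated by $\alpha^2$ and $\alpha^\perp$. Induction gives $\alpha^{2n-1}\alpha^{(n)}\in B_s$ for $n\ge1$. So the element in (1) lies in $B_s+\alpha B_s$, and being invariant it lies in $B_s$.

For (2), clearly $B_{G'}\subset B_i$. An element $b$ of the intersection is $G'$-invariant, and therefore lies in $B_s$ for every reflection $s\in G'$. The map $\h\to\h/G'$ is \'etale off the mirrors. Hence $b$ is a differential polynomial in the basic invariants whose coefficients are rational functions with poles at most on the discriminant. The map $\h/\langle s\rangle\to\h/G'$ is \'etale at the generic point of the mirror of $s$, and $b\in B_s$. So the coefficients have no pole along any divisor, and they are polynomials.
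\end{proof}

\subsection{Heisenberg algebra and Virasoro subalgebras}

Let $\pi$ be the Heisenberg vertex algebra generated by $\h$, with $[a_\lambda b]=(a,b)\lambda$. We identify $\pi$ with $B$ as a vector space by means of Wick ordered monomials. This identification commutes with $\partial$ and with the orthogonal group of $\h$.

Let $\pi^k$ be the span of the monomials of order at least $k$; this is Li's filtration \cite{Li}. By Wick's theorem the normally ordered product of $\pi$ agrees with the product of $B$, and the $\lambda$-bracket of $\pi$ agrees with that of $B$, up to terms whose order is higher by at least two. For a subspace $V\subset\pi$ graded by weight, let $\gr V\subset B$ be the span of the \textbf{symbols} of its elements, that is, of their parts of lowest order. The spaces $V$ and $\gr V$ have the same dimension in each weight.

\begin{lem}\label{symbol}
A graded vertex subalgebra $V\subset\pi$ with $\gr V=B_G$ is a $W$-algebra of type $G$.
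\end{lem}

\begin{proof}
Choose $W_i\in V$ of weight $d_i$ with symbol $u_i$. The symbols of the ordered monomials in the $W_i^{(n)}$ are the monomials in the $u_i^{(n)}$. So these ordered monomials form a basis of $V$ adapted to the filtration. The bracket $[W_i{}_\lambda W_j]$ has no part of order $0$, and its part of order $1$ is \eqref{hydro}.
\end{proof}

For a simple Lie algebra $\g$ with Weyl group $G$ and a noncritical level $k$, the Miura map embeds $\W^k(\g)$ in $\pi$, and the associated graded of its image is $B_G$ \cite{FF}, \cite[Section 5]{Ara}. Thus $\W^k(\g)$ is a $W$-algebra of type $G$. If $\g$ is simply laced with Coxeter number $h$, its central charge is
\begin{equation}\label{cADE}
c=r\Big(1-h(h+1)\frac{(k+h-1)^2}{k+h}\Big).
\end{equation}

Now let $G$ be arbitrary and fix numbers $Q_1,\dots,Q_r$. The field
\[
T_i=\tfrac12\alpha_i^2+Q_i\alpha_i'
\]
is a Virasoro field commuting with $\alpha_i^\perp\subset\h$. Let $K_i\subset\pi$ be the vertex subalgebra generated by $T_i$ and $\alpha_i^\perp$. It is spanned by ordered monomials in these fields and their derivatives. The symbols of these monomials form a basis of $B_i$, so $\gr K_i=B_i$. We put
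\[
\W(G,Q)=K_1\cap\dots\cap K_r.
\]
Let $\rho\in\h$ be defined by $(\rho,\alpha_i)=Q_i$ for all $i$. Then
\begin{equation}\label{L}
L=\tfrac12\sum_a x_a^2+\rho'
\end{equation}
is a conformal vector of $\pi$ with central charge $r-12(\rho,\rho)$, and it belongs to every $K_i$. By Lemma \ref{hartogs} we have $\gr\W(G,Q)\subset B_G$. The problem is to achieve equality.

\section{Reduction to rank two}

\subsection{The gluing condition}

We first prove a statement about the commutative algebra $B$. Let $G_{ij}=\langle s_i,s_j\rangle$.

\begin{prop}\label{glue}
Let $\delta_1,\dots,\delta_r\in B$ satisfy $\delta_i-\delta_j\in B_i+B_j$ for all $i,j$. Then there is $\delta\in B$ such that $\delta-\delta_i\in B_i$ for all $i$.
\end{prop}

\begin{proof}
We may assume that all $\delta_i$ have the same order $k$, and throughout the proof we take all modules in order $k$. For $i\ne j$ choose $\delta_{ij}=\delta_{ji}$ with $\delta_{ij}-\delta_i\in B_i$ and $\delta_{ij}-\delta_j\in B_j$.

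\emph{Step 1.} Consider the affine involutions $b\mapsto\delta_i+s_i(b-\delta_i)$ of $B$. Those with indices $i$ and $j$ have the common fixed point $\delta_{ij}$, so they satisfy the Coxeter relations. They define an affine action of the finite group $G$, and this action has a fixed point. Subtracting it from all $\delta_i$ and $\delta_{ij}$, we may assume that $\delta_i\in B^{s_i}$. Then $\delta_{ij}\in B^{G_{ij}}$.

\emph{Step 2.} Let $C_i$ be the facet of the closed fundamental chamber fixed by $s_i$, and let $C_{ij}=C_i\cap C_j$. To a facet $gC_i$, lying in the mirror of $s=gs_ig^{-1}$, we attach the class of $g\delta_i$ in $B^s/B_s$. This class depends only on the facet. Likewise $g\delta_{ij}$ depends only on the face $gC_{ij}$, and it represents the class of every facet that contains this face.

The facets in a given mirror are the chambers of a hyperplane arrangement in that mirror. Any two of them are therefore joined by a chain of facets in the mirror in which neighbours share a face $gC_{ij}$. So the class depends only on $s$, and we call it $z_s$.

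Let $x\in\h$ be a point whose stabilizer $G_x$ has rank at most two. Then $G_x$ is conjugate to some $G_{ij}$ or $\langle s_i\rangle$, or it is trivial. In each case there is $\delta_x\in B^{G_x}$ that represents $z_s$ for all reflections $s\in G_x$.

\emph{Step 3.} Consider the diagonal map of $R$-modules
\[
\varphi:B^G\longrightarrow\bigoplus_s B^s/B_s .
\]
Its kernel is $B_G$ by Lemma \ref{hartogs}. It suffices to show that $z=(z_s)$ is in its image. Let $J\subset R$ be the ideal of all $f$ such that $fz$ is in the image. We claim that $J$ does not vanish at a point $x$ as in Step 2.

Choose $\psi\in\C[\h]^{G_x}$ that is nonzero at $x$, vanishes at the other points of the orbit $Gx$, and is divisible by $\alpha^{2k}$ for every root $\alpha$ with $\alpha(x)\ne0$. Put
\[
f=\sum_{g\in G/G_x}g\psi\in R,\qquad b=\sum_{g\in G/G_x}g(\psi\delta_x)\in B^G .
\]
Then $f(x)\ne0$. Fix a reflection $s$ with root $\alpha$. If $s$ fixes $gx$, then $g\psi$ is $s$-invariant and $g\delta_x$ represents $z_s$. The other terms of $f$ and of $b$ are divisible by $\alpha^{2k}$, and their sums are $s$-invariant. By Lemma \ref{hartogs}(1) they contribute nothing to $fz_s$ or to the class of $b$ in $B^s/B_s$. Hence $\varphi(b)=fz$, which proves the claim.

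\emph{Step 4.} If $J=R$ we are done. Otherwise the zero set of $J$ has codimension at least three, so $J$ contains a regular sequence $f_1,f_2,f_3$. Write $f_lz=\varphi(b_l)$. The elements $f_lb_n-f_nb_l$ lie in the free $R$-module $B_G$ and form a Koszul $2$-cocycle. The Koszul cohomology of a regular sequence of length three vanishes in degree two. So after changing the $b_l$ by elements of $B_G$ we have $f_lb_n=f_nb_l$.

The polynomials $f_1,f_2$ form a regular sequence in $\C[\h]$ as well. Hence $b_l=f_lb$ for some $b\in B^G$, and $z-\varphi(b)$ is killed by $f_1$ and $f_2$. Finally, suppose that $v\in B^s$ and $f_1v,f_2v\in B_s$. Since $B_s$ is free over $\C[\h]^s$, the equality $f_2(f_1v)=f_1(f_2v)$ gives $f_1v\in f_1B_s$, so $v\in B_s$. Therefore $z=\varphi(b)$.
\end{proof}

\begin{thm}\label{ranktwo}
Suppose that
\begin{equation}\label{pair}
\gr(K_i\cap K_j)=B_i\cap B_j
\end{equation}
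for all $i\neq j$. Then $\gr\W(G,Q)=B_G$, so $\W(G,Q)$ is a $W$-algebra of type $G$.
\end{thm}

\begin{proof}
By \eqref{pair}, the spaces $K_i+K_j$ and $B_i+B_j$ have the same dimension in each weight. Hence the inclusion $B_i+B_j\subset\gr(K_i+K_j)$ is an equality.

Let $u$ be one of the basic invariants. We work in the weight of $u$ and show, by induction on $k\ge1$, that some $w\in\pi$ with symbol $u$ lies in $K_i+\pi^k$ for all $i$. For $k=1$ take $w=u$. Given $w$, choose $w_i\in K_i$ with $w-w_i\in\pi^k$, and let $\delta_i$ be the part of order $k$ of $w-w_i$. Since $w_j-w_i\in(K_i+K_j)\cap\pi^k$, we have $\delta_i-\delta_j\in B_i+B_j$. Proposition \ref{glue} gives an element $\delta$, which we can take of order $k$ and of the weight of $u$. Then $w-\delta\in K_i+\pi^{k+1}$ for all $i$.

In a fixed weight $\pi^k$ vanishes for large $k$. So $u$ is the symbol of an element of $\W(G,Q)$. As $\gr\W(G,Q)$ is a differential subalgebra of $B_G$, it equals $B_G$. Lemma \ref{symbol} completes the proof.
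\end{proof}

\subsection{The pentagon condition}

Let $\tau=(1+\sqrt5)/2=2\cos(\pi/5)$.

\begin{prop}\label{pentagon}
Let $m$ be the order of $s_is_j$. Condition \eqref{pair} holds in each of the following cases:
\begin{enumerate}
\item $m=2$;
\item $m=3$ and $Q_i=Q_j$;
\item $m=5$, $Q_i=Q_j=Q$ and $Q^2=-\tau^3/2$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{hartogs}(2) it is enough to lift the basic invariants of $G_{ij}$ to $K_i\cap K_j$. The vectors orthogonal to $\alpha_i$ and $\alpha_j$ lie in $K_i\cap K_j$. So we may work in the plane of these two roots and take $(i,j)=(1,2)$. For $m=2$ the fields $T_1$ and $T_2$ are the required lifts.

Let $m$ be $3$ or $5$, and put $Q=Q_1=Q_2$. The field $L$ of \eqref{L} lifts the quadratic invariant. Put $\phi=\pi/2m$ and choose orthonormal coordinates $x,z$ such that
\[
p:=\alpha_1=x\sin\phi+z\cos\phi,\qquad\alpha_2=x\sin\phi-z\cos\phi .
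\]
Let $y=x\cos\phi-z\sin\phi$ and $T=T_1$. Then $K_1$ is generated by $T$ and $y$. The reflection $\sigma:z\mapsto-z$ exchanges $K_1$ with $K_2$ and fixes $L$. An element, or its class modulo $\partial\pi$, will be called \emph{odd} if $\sigma$ changes its sign. The second basic invariant
\[
v=\operatorname{Re}(y+\mathbf{i}p)^m=-\operatorname{Im}(x+\mathbf{i}z)^m
\]
is odd.

\emph{It suffices to find $w\in K_1$ of weight $m$, with symbol $v$, that is odd modulo $\partial\pi$.} To see this, let $L_1$ be the mode of $L$ that lowers the weight by one. On the weight $n$ subspace of $\pi$ we have $L_1\partial=\partial L_1+2n$. The nonzero eigenvalues of $\partial L_1$ in weight $n$ are those of $L_1\partial$ in weight $n-1$. By induction, $L_1\partial$ has positive eigenvalues in every positive weight. It preserves $K_1$, and so
\[
W=w-\partial(L_1\partial)^{-1}L_1w
\]
belongs to $K_1$, has symbol $v$, and is killed by $L_1$. We have $W+\sigma W=\partial b$ for some $b$ of weight $m-1$. Applying $L_1$ gives $b=0$. Hence $W=-\sigma W\in K_1\cap K_2$, as required.

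The classes of $p'y$ and $p'''y$ modulo $\partial\pi$ are odd, because they are skew-symmetric in $(p,y)$ and $\det\sigma=-1$. For $m=3$ we can therefore take
\[
w=y^3-6Ty=v-6Qp'y .
\]

Let $m=5$. By Wick's theorem the normally ordered square of $T$ is
\begin{equation}\label{TT}
(TT)=\tfrac14p^4+Qp^2p'+Q^2(p')^2+\tfrac12pp''+\tfrac13Qp'''.
\end{equation}
We look for $w$ in the form
\[
w=y^5-20\,Ty^3+20\,(TT)y+a_1Tyy'+a_2Ty''+a_3y(y')^2
\]
and examine its parts of orders $0,1,2,3$.

The part of order $0$ is $y^5-10p^2y^3+5p^4y=v$. The part of order $3$ is a multiple of $p'''y$ modulo $\partial\pi$. Both are odd.

The part of order $1$ is the one-form $20Q(p^2y-y^3)\,dp+\frac12a_1p^2y\,dy$, in which $dp,dy$ stand for $p',y'$. Its differential is
\[
(20Qp^2-60Qy^2-a_1py)\,dy\wedge dp .
\]
The one-form is odd modulo exact forms precisely when the quadratic form in parentheses has no $xz$ term. The coefficient of $xz$ is $80Q\sin2\phi-a_1\cos2\phi$. So we take $a_1=80Q\tan2\phi$.

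After integration by parts, the part of order $2$ is
\begin{equation}\label{ordertwo}
(20Q^2-10)\,y(p')^2+a_1Q\,yp'y'-(10+a_2)\,pp'y'+a_3\,y(y')^2 .
\end{equation}
Compare it with the odd element
\begin{align*}
\Xi&=\sin^2\!\phi\;z\big((x')^2-(z')^2\big)+\cos2\phi\;xx'z'\\
&=\sin\phi\cos2\phi\;y\big((p')^2-(y')^2\big)+\cos\phi\,(2\cos2\phi-1)\,yp'y'+\sin\phi\;pp'y' .
\end{align*}
The constants $a_2$ and $a_3$ are still free. So \eqref{ordertwo} can be made a multiple of $\Xi$ provided that
\[
(20Q^2-10)\cos\phi\,(2\cos2\phi-1)=80Q^2\sin\phi\sin2\phi .
\]
Since $2\cos2\phi=\tau$, this equation reads
\begin{equation}\label{golden}
(2Q^2-1)(\tau-1)=4Q^2(2-\tau).
\end{equation}
Using $\tau-1=\tau^{-1}$ and $5-3\tau=\tau^{-4}$, we see that its solution is $Q^2=-\tau^3/2$.
\end{proof}

\section{Some results from Poisson cohomology}

This section prepares the proof of Theorem \ref{unique}. Let $P$ be the Hamiltonian operator of the bracket \eqref{hydro}. A \textbf{$2$-cocycle} is a matrix $\Pi^{ij}\in B_G[\lambda]$, with entries of weight $d_i+d_j-1$, that is a first order deformation of this Poisson bracket. It is a \textbf{coboundary} if the deformation is induced by an infinitesimal change of generators $u_i\mapsto u_i+Y_i$, with $Y_i\in B_G$ of weight $d_i$.

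\begin{thm}\label{H2}
Every $2$-cocycle of order $k\ge2$, $k\ne3$, is a coboundary. The space of $2$-cocycles of order $3$ modulo coboundaries has dimension at most the number of conjugacy classes of reflections in $G$.
\end{thm}

Let $X=\h/G$, let $X_0\subset X$ be the complement of the discriminant, and let $Z\subset X$ be the image of the pairwise intersections of the mirrors.

We use the standard description of Poisson cohomology by odd variables \cite{Get,LZ}. For $U$ affine and \'etale over $X$, let $\A(U)$ be the algebra of differential polynomials on $U$, extended by odd variables $\theta_i^{(n)}$ of weight $n+1-d_i$ and order $n$. The $\theta_i$ transform as the components of a covector. The \textbf{degree} of a monomial is the number of its odd factors. The bracket defines a differential $d$ on $\A(U)$ that commutes with $\partial$ and satisfies $du=P\theta$. It preserves the weight and raises the degree and the order by one.

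The Poisson complex is $\F=\A/\partial\A$. Its elements of degrees $0,1,2$ are local functionals, evolutionary vector fields and skew-symmetric brackets. Our cocycles $\Pi$ and vector fields $Y$ are represented by densities of weight $1$. If $H(\A)$ is concentrated in weight $0$, the long exact sequence of $\partial$ gives isomorphisms
\begin{equation}\label{conn}
H^j(\F)_{\text{weight }1}\simeq H^{j+1}(\A),\qquad \textstyle\int a\mapsto\omega,\quad\text{where } da=\partial\omega .
\end{equation}
They preserve the order.

Let $U$ be the complement of a central hyperplane arrangement in a space with a constant metric. In orthonormal coordinates $dx_a^{(n)}=\theta_a^{(n+1)}$ and $d\theta_a=0$. The pairs $(x_a^{(n)},\theta_a^{(n+1)})$ with $n\geq1$ generate an acyclic factor of $\A(U)$. What remains is the de Rham complex of $U$, with $dx_a=\theta_a'$, tensored with the exterior algebra $\Lambda(\theta)$ on the $\theta_a$. By Brieskorn's theorem \cite{Bri}, the de Rham cohomology is isomorphic to the algebra $\OS(U)$ generated by the logarithmic differentials of the equations of the hyperplanes. Therefore
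\begin{equation}\label{flat}
H(\A(U))=\OS(U)\otimes\Lambda(\theta).
\end{equation}
Here everything has weight $0$, and a $j$-form has order $j$. The cohomology of $\A(X_0)$ is the $G$-invariant part of \eqref{flat} for the arrangement of mirrors.

\subsection{Polar parts along a mirror}

Let $s$ be a reflection with unit root $p$, and let $M$ be its mirror with the other mirrors removed. Put $t=p^2/2$. The map $\h/\langle s\rangle\to X$ is \'etale along $M$, and the metric on $\h/\langle s\rangle$ is a product. The transversal factor has the complex
\[
\T=\C[t^{(n)},\vartheta^{(n)}],\qquad dt=2t\vartheta'+t'\vartheta,\qquad d\vartheta=\vartheta\vartheta',
\]
where $\theta_p=p\vartheta$ is the odd variable dual to $p$. Taylor expansion in $t$ identifies the polar parts along $M$ with the complex
\[
\A_\pol=(\T[t^{-1}]/\T)\otimes\A(M).
\]
The operator $\partial$ is injective on $\A_\pol$. Indeed, if $t^{n+1}\mu=0\ne t^n\mu$, then $t^{n+1}\partial\mu=-(n+1)t't^n\mu\neq0$. We put $\F_\pol=\A_\pol/\partial\A_\pol$.

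\begin{lem}\label{polar}
We have
\[
H(\A_\pol)=\Big(\C\,\frac{dt}{t}\oplus\C\,\gamma\Big)\otimes H(\A(M)),
\]
where $\gamma$ has degree $2$, order $2$ and weight $0$. In particular \eqref{conn} holds for $\F_\pol$. The polar part along $M$ of an $s$-invariant element $\omega_0$ of \eqref{flat} is $\frac{dt}{2t}\otimes\operatorname{Res}_M\omega_0$.
\end{lem}

\begin{proof}
On $\T$ the anticommutator of $d$ with $\partial/\partial\vartheta'$ is the weight operator. So $H(\T)$ is computed by the part of weight $0$, which has the basis $1,\vartheta',\vartheta\vartheta'',\vartheta\vartheta'\vartheta''$. Since $d\vartheta'=\vartheta\vartheta''$, the space $H(\T)$ is spanned by $1$ and the Gelfand--Fuchs class $\vartheta\vartheta'\vartheta''$. Taking $s$-invariants in \eqref{flat} for $U=\C^*$ shows that $H(\T[t^{-1}])$ is spanned by $1$ and $dt/t$. The long exact sequence and the K\"unneth formula give the first statement, with $d\gamma=\vartheta\vartheta'\vartheta''$.

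For the last statement write $\omega_0=(dp/p)\,\omega_1+\omega_2$, where $\omega_1$ and $\omega_2$ are $s$-invariant and regular along $M$ on $\h$. The $s$-invariant polynomials in $p$, $dp$ and $\theta_p$ are generated by $p^2$, $p\,dp$, $p\theta_p$ and $\theta_p\,dp$. These four elements lie in $\T$, and so do their products with $dp/p$. Hence only the restriction of $\omega_1$ to $M$ contributes. This restriction does not involve $\theta_p$, by invariance.
\end{proof}

\subsection{Strata of codimension two}

Let $\Omega$ be the sheaf on $X$ of variational one-forms, that is, of $r$-tuples of differential polynomials. The operator $P$ maps $\Omega$ to the sheaf of evolutionary vector fields. Both sheaves are direct sums of vector bundles.

\begin{lem}\label{inj}
The operator $P$ is injective on the local cohomology group $H^2_Z(X,\Omega)$.
\end{lem}

\begin{proof}
Since $X$ is smooth and $Z$ has pure codimension two, this group embeds in the sum of its localizations at the generic points of $Z$. After an \'etale base change we may replace $X$ by $\h/G'$, where $G'$ is dihedral of order $2m$. Then $Z$ is given by two coordinates $t=v=0$, and $P$ is the direct sum of a $2\times2$ block and copies of $\partial$.

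The components of a local cohomology class lie in a differential module $N=\bigcup_nN_n$. Here $N_n$ is the annihilator of $(t,v)^{n+1}$, and $N_{-1}=0$. Multiplication by $t'$ and by $v'$ is injective on $N$. Multiplication by $t$ or $v$ maps $N_n$ to $N_{n-1}$, while $\partial$ maps $N_n$ to $N_{n+1}$.

For $0\le a<m$ consider the operator $D_a=mv\partial+av'$, which preserves each $N_n$. We claim that it is injective on $N_n/N_{n-1}$. For $\mu\in N_n$ and $i+j=n$ we have $t^iv^{j+1}\mu=0$, and therefore
\[
t^iv^jD_a\mu=\big(a-m(j+1)\big)\,v'\,t^iv^j\mu-mi\,t'\,t^{i-1}v^{j+1}\mu .
\]
If $D_a\mu\in N_{n-1}$, the left side vanishes. Induction on $i$ then gives $t^iv^j\mu=0$ for all $i+j=n$, which is the claim. The case $a=0$ shows that $\partial$ is injective on $N$.

For $m=2$ we take for $t$ and $v$ the halved squares of the two roots. The block is then $\operatorname{diag}(2t\partial+t',\,2v\partial+v')$, and the claim applies to both entries. For $m\ge3$ we take $t=\zeta_+\zeta_-$ and $v=\zeta_+^m+\zeta_-^m$, where $\zeta_\pm$ are isotropic coordinates with $(\zeta_+,\zeta_-)=1$. The block is
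\[
\begin{pmatrix}2t\partial+t'&D_{m-1}\\ D_1&m^2\big(2t^{m-1}\partial+(t^{m-1})'\big)\end{pmatrix}.
\]
It preserves the filtration, and its lower right entry maps $N_n$ to $N_{n-1}$. By the claim it is injective on each graded piece, and so it is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{H2}]
Let $\Pi$ be a $2$-cocycle of order $k\ge2$.

\emph{Step 1: $\Pi$ is a coboundary on $X_0$.} Represent $\Pi$ by a polynomial density $a$ and write $da=\partial\omega$. Then $\omega\in\A(X)$ is closed, of degree $3$ and order $k$. On $X_0$ it is cohomologous to a $G$-invariant element $\omega_0\in\OS^k\otimes\Lambda^{3-k}(\theta)$, and $\omega_0=0$ if $k>3$. Since $\omega$ has no polar part, Lemma \ref{polar} shows that the residue of $\omega_0$ along each mirror is zero in $H(\A(M))$. By \eqref{flat} applied to $M$, it is zero as a form. So the coefficients of $\omega_0$ are polynomial $k$-forms of weight $0$, and they vanish. By \eqref{conn}, $\Pi=dY$ for a vector field $Y$ on $X_0$ of order $k-1$.

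\emph{Step 2: the polar parts of $Y$.} Since $dY$ is regular, $Y$ defines for each mirror a class of order $k-1$ in $H^1(\F_\pol)\simeq H^2(\A_\pol)$. By Lemma \ref{polar},
\[
H^2(\A_\pol)=\Big(\frac{dt}t\otimes\Lambda^1(\theta)\Big)\oplus\Big(\frac{dt}t\otimes\OS^1(M)\Big)\oplus\C\gamma ,
\]
where the $\theta$'s are those of $M$. The three summands have orders $1$, $2$ and $2$. So the classes vanish if $k\ge4$.

Let $k=2$. The classes are $\frac{dt}{t}\otimes\ell_M$, for a $G$-equivariant family of linear forms $\ell_M$ in the $\theta$'s. The sum of these expressions over all mirrors is an element of $H^2(\A(X_0))$ with the same polar classes. By \eqref{conn} it comes from a closed vector field on $X_0$. Subtracting this field from $Y$, we make all the classes zero.

Let $k=3$, and let $\gamma_M(\Pi)$ be the coefficient of $\gamma$. By \eqref{conn}, \eqref{flat} and Lemma \ref{polar}, a closed vector field on $X_0$ has no $\gamma$ component. So $\gamma_M(\Pi)$ is a well defined linear function of $\Pi$, and it depends only on the $G$-orbit of $M$. We assume from now on that all $\gamma_M(\Pi)$ vanish. It then suffices to prove that $\Pi$ is a coboundary.

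The remaining class is a closed two-form $\beta=\frac{dt}t\wedge\eta=\frac12\sum\beta_{ab}\,dx_a\wedge dx_b$ with $\eta\in\OS^1(M)$. The variational one-form $\xi_b=\sum_a\beta_{ba}x_a'$ is closed, being locally a variational derivative. The vector field $P\xi$ has the density $\sum\beta_{ab}x_a'\theta_b'$. Since $\beta$ is closed,
\[
d\Big(\sum\beta_{ab}x_a'\theta_b'\Big)=\partial\Big(\tfrac12\sum\beta_{ab}\theta_a'\theta_b'\Big).
\]
Hence $P\xi$ has the class $\beta$.

A vector field whose class is zero has the polar part of a Hamiltonian vector field. Thus in all cases the polar part of $Y$ along $M$ is $P\xi_M$, where $\xi_M$ is the polar part of a closed variational one-form. By averaging we make the family $(\xi_M)$ equivariant.

\emph{Step 3: removing the poles.} The family $(\xi_M)$ is a section, over $X\setminus Z$, of the sheaf of polar parts of $\Omega$ along the discriminant. The obstruction to realizing it by a one-form on $X_0$ lies in $H^1(X\setminus Z,\Omega)=H^2_Z(X,\Omega)$. The operator $P$ sends it to the corresponding obstruction for the family $(P\xi_M)$. That obstruction is zero, because this family is realized by $Y$. By Lemma \ref{inj} there is a one-form $\xi$ on $X_0$ with polar parts $\xi_M$.

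The variational differential of $\xi$ has no poles, so it is a closed polynomial variational two-form. The variational complex of a differential polynomial algebra is exact \cite{BDK}. After subtracting a polynomial one-form we may therefore assume that $\xi$ is closed. Then $P\xi$ is locally Hamiltonian, so $d(Y-P\xi)=\Pi$. The vector field $Y-P\xi$ has no poles along any divisor, so it is polynomial. Its component of the appropriate weight and order exhibits $\Pi$ as a coboundary.
\end{proof}

\section{Polynomial Frobenius manifolds and their $W$-algebras}

To apply Theorem \ref{H2} we compare two $W$-algebras order by order.

\begin{prop}\label{compare}
Let $V$ and $\widetilde V$ be $W$-algebras of type $G$, with generators $W_i,\widetilde W_i$ and coefficients $P_l,\widetilde P_l$ as in \eqref{ope}.
\begin{enumerate}
\item If $P_l=\widetilde P_l$ for all $l$, then $V\simeq\widetilde V$.
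\item Let $k\geq2$ and suppose that $P_l=\widetilde P_l$ for $l<k$. Then $\Pi=\widetilde P_k-P_k$ is a $2$-cocycle. If it is a coboundary, the generators of $\widetilde V$ can be changed so that $P_l=\widetilde P_l$ for $l\le k$. This change does not affect $\widetilde W_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eps$ be a variable. In case (1) let $S$ be the diagonal of $\C[\eps]\times\C[\eps]$. In case (2) let $S$ be the ring of pairs of polynomials that are congruent modulo $\eps^{k-1}$. Let $D\subset V[\eps]\times\widetilde V[\eps]$ be the vertex subalgebra over $S$ generated by $w_i=\eps^{d_i}(W_i,\widetilde W_i)$. Counting weights in \eqref{ope} gives
\[
[w_i{}_\lambda w_j]=\eps^2\sum_{l\geq1}\big(\eps^{l-1}P^{ij}_l,\ \eps^{l-1}\widetilde P^{ij}_l\big)(w),
\]
and the coefficients of the sum lie in $S$. So $D/\eps^2D$ is generated by mutually commuting elements. It is therefore commutative, and it is spanned by the ordered monomials in the $w_i^{(n)}$.

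The algebra $D$ is nonnegatively graded by the powers of $\eps$. By the graded Nakayama lemma these monomials span $D$ over $S$. They are linearly independent, as one sees in each factor. In case (1), setting $\eps=1$ turns $D$ into the graph of an isomorphism.

In case (2) we have $S/\eps S=\C[\kappa]/(\kappa^2)$, where $\kappa=(0,\eps^{k-1})$. The bracket $\eps^{-2}[\,\cdot\,{}_\lambda\,\cdot\,]$ makes $D/\eps D$ a Poisson vertex algebra over this ring. Its generators have the bracket $P_1+\kappa\Pi$, so $\Pi$ is a $2$-cocycle.

Suppose that $\Pi$ is a coboundary. Then there are $Y_i\in B_G$, of weight $d_i$ and order $k-1$, such that the elements $w_i+\kappa Y_i(w)$ have the bracket $P_1$ in $D/\eps D$. Their ordered monomials again form an $S$-basis of $D$. Passing to these elements leaves $W_i$ alone and replaces $\widetilde W_i$ by $\widetilde W_i+Y_i(\widetilde W)$. The new structure constants, divided by $\eps^2$, lie in $\C+\eps S$. So their two components agree modulo $\eps^k$, which means that $P_l=\widetilde P_l$ for $l\leq k$. Finally $Y_1=0$, since $B_G$ has no element of weight $2$ and positive order.
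\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$ be $H_2$, $H_3$ or $H_4$, and take all $Q_i$ equal to a number $Q$ with $Q^2=-\tau^3/2$. Every product $s_is_j$ with $i\neq j$ has order $2$, $3$ or $5$. By Proposition \ref{pentagon} and Theorem \ref{ranktwo}, $\W(G,Q)$ is a $W$-algebra of type $G$, with $W_1=L$.

To find its central charge, let $n=(n_i)$ solve the equations $\sum_j2(\alpha_i,\alpha_j)n_j=1$. Then $\rho=2Q\sum n_i\alpha_i$, and
\[
c=r-12(\rho,\rho)=r+12\tau^3\sum_in_i .
\]
Number the Coxeter diagram linearly, starting with the edge labelled $5$. We find
\[
\begin{array}{c|c|c}
G&n&c\\ \hline
H_2&(1+\tau,\ 1+\tau)&74+120\tau\\
H_3&(3+\frac92\tau,\ 4+5\tau,\ \frac52+\frac52\tau)&405+660\tau\\
H_4&(26+42\tau,\ 33+51\tau,\ 23+34\tau,\ 12+17\tau)&4588+7440\tau
\end{array}
\]
These are the values in the theorem with the upper sign.

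For the lower sign, apply to all structure constants an automorphism of $\C$ that sends $\sqrt5$ to $-\sqrt5$. It carries $G$ to a finite reflection subgroup of $O_r(\C)$ with the same degrees. This subgroup is conjugate in $O_r(\C)$ to a real reflection group, which is of the same type as $G$ because the degrees determine the type. The result is therefore a $W$-algebra of type $G$ with the conjugate central charge.

An irreducible finite Coxeter group of rank at least three is either a Weyl group or one of $H_3$ and $H_4$. For a Weyl group we have the algebras $\W^k(\g)$. The last assertion of the theorem now follows from the classification of Dubrovin and Hertling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
In types $A$, $D$, $E$ and $H$ all reflections are conjugate. By Theorem \ref{H2}, the space $E$ of $2$-cocycles of order $3$ modulo coboundaries has dimension at most one. For such a cocycle $\Pi$, let $\ell(\Pi)$ be the coefficient of $\lambda^3$ in $\Pi^{11}$. It vanishes on coboundaries, since $Y_1=0$, and so it is a linear function on $E$.

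Let $V$ and $\widetilde V$ be $W$-algebras of type $G$ with central charges $c$ and $\tilde c$. By Theorem \ref{H2} and Proposition \ref{compare} we can arrange that $P_2=\widetilde P_2$. Then $\Pi=\widetilde P_3-P_3$ is a $2$-cocycle with $\ell(\Pi)=(\tilde c-c)/12$. There do exist two $W$-algebras of type $G$ with different central charges, by \eqref{cADE} or by Theorem \ref{main}. Hence $\ell$ is nonzero, and so it is injective on $E$.

If $c=\tilde c$, it follows that $\Pi$ is a coboundary, and we can arrange that $P_3=\widetilde P_3$. All cocycles of higher order are coboundaries. After finitely many steps all the coefficients agree, and $V\simeq\widetilde V$. The last assertion follows because \eqref{cADE} takes every complex value at some noncritical level.
\end{proof}

\subsection{Conclusions and remarks}

The term $-1$ in equation \eqref{golden} comes from the contraction $\frac12pp''$ in \eqref{TT}. Without it the equation has no solution with $Q\neq0$. This is the sense in which the algebras of type $H$ exist only after quantization.

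Formula \eqref{cADE} is invariant under $k+h\mapsto(k+h)^{-1}$. So Theorem \ref{unique} contains the Feigin--Frenkel self-duality of the simply laced $W$-algebras at all noncritical levels.

Some questions are not settled here. We have not shown that the central charges in Theorem \ref{main} are the only possible ones for $H_3$ and $H_4$, nor that these algebras are simple or unitary. For $B_r$, $F_4$ and $G_2$, Theorem \ref{H2} leaves at most two parameters, and we have not determined whether the algebras $\W^k(\g)$ exhaust the possibilities. The dihedral groups $I_2(m)$ with $m\geq7$ are not treated.

\end{document}
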